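\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Main Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rank}{rank}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathbb{G}}
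\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\kk}{\mathbf{k}}
\renewcommand{\phi}{\varphi}

\title[Affine $G$-varieties via the automorphism group]
{Characterizing affine $G$-varieties over infinite fields via the automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\kk$ be an infinite field of any characteristic and let $G$ be a split reductive group of semisimple rank at least four. We show that every normal affine variety with a faithful $G$-action can be recovered from its abstract automorphism group, among normal affine varieties and up to an automorphism of $\kk$. The variety need not be smooth or spherical, and $\kk$ may be countable or imperfect. The proof rests on a quasi-polynomial bound for the degree of a product of commuting automorphisms of subexponential degree growth.
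\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a theorem of Kraft \cite{Kr17}, a connected complex affine variety whose automorphism ind-group is that of $\AA^n$ is isomorphic to $\AA^n$. Cantat, Regeta and Xie \cite[Theorem~A]{CRX23} showed that the abstract group suffices when the ground field is algebraically closed and uncountable, and they pointed to the problem of weakening these assumptions on the field. Toric varieties were studied by Liendo, Regeta and Urech \cite{LRU}. For other reductive groups, Regeta and van Santen obtained the following result.

\begin{theorem}[{\cite{RvS21}}]\label{thm.RvS}
Over an algebraically closed field of characteristic zero, let $X$ be a smooth affine $G$-spherical variety which is not a torus, and let $Y$ be a smooth irreducible affine variety. If there is an isomorphism $\Aut(X)\simeq\Aut(Y)$ that preserves algebraic subgroups, then $X$ and $Y$ are isomorphic as $G$-varieties.
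\end{theorem}

\begin{remark}
For uncountable fields, the assumption on algebraic subgroups is removed in \cite{RvS}, at the price of a field automorphism. Singular toric varieties are treated there as well. Both articles recover the weight monoid of $X$. Outside the toric case they then apply Losev's solution of the Knop conjecture \cite{Lo09}, which requires smoothness, sphericity and characteristic zero.
\end{remark}

In this article we recover the coordinate ring itself. The ground field $\kk$ is \emph{any infinite field}, of characteristic $p\geq0$. Varieties are geometrically integral, and $\Aut(X)$ is the abstract group of $\kk$-automorphisms of $X$.

\begin{maintheorem}\label{main.A}
Let $G$ be a split connected reductive $\kk$-group of semisimple rank at least $4$, acting with finite kernel on a normal affine variety $X$. Let $Y$ be a normal affine variety and let $\theta\colon\Aut(X)\to\Aut(Y)$ be a group isomorphism. Then there is an isomorphism of schemes $f\colon X\to Y$, lying over an automorphism of $\kk$, such that
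\[
\theta(g)=f\circ g\circ f^{-1}\qquad\text{for all } g\in G(\kk).
\]
\end{maintheorem}

This is proven in Sect.~\ref{sec.G}. For these groups it covers all affine spherical varieties, including the singular ones, and normal affine $G$-varieties of any complexity. It also covers $Z\times\AA^5$ for every normal affine variety $Z$. The field may be a number field, $\overline{\FF}_p$ or $\FF_p(t)$. Over $\QQ$, $\RR$ and $\QQ_\ell$, which have no non-trivial automorphisms, $f$ is an isomorphism of varieties.

Neither the normality nor the field automorphism can be omitted, see Sect.~\ref{sec.examples}. Some condition on $G$ is needed, since the statement fails for tori \cite{RvS21}, but we do not claim that the bound $4$ is optimal. We also do not claim that $f$ induces $\theta$ on all of $\Aut(X)$, and we do not treat finite fields or quasi-affine varieties.

In positive characteristic, the first half of the proof gives a birational statement that needs no reductive group.

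\begin{maintheorem}\label{main.B}
Assume $p>0$. Let $X$ be an affine variety of dimension at least $3$ on which $\GG_a^2$ acts with two-dimensional general orbits. If $Y$ is an affine variety with $\Aut(X)\simeq\Aut(Y)$, then there is a field isomorphism $\kk(X)\simeq\kk(Y)$ that maps $\kk$ onto $\kk$.
\end{maintheorem}

This is Corollary~\ref{cor.birational}. For groups of birational transformations of complex ruled varieties, a result of the same kind is due to Chen, Esser, Regeta, Urech and van Santen \cite{CERUS}.

Like \cite{CRX23} and \cite{RvS}, we study maximal commutative unipotent subgroups of $\Aut(X)$. In those articles uncountability guarantees that the image of such a subgroup under $\theta$ contains an algebraic group of positive dimension. We use the following estimate instead. Call an automorphism $g$ \emph{slow} if $\deg(g^j)^{1/|j|}\to1$ as $|j|\to\infty$.

\begin{maintheorem}\label{main.C}
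Let $Z\subset\AA^N$ be an affine variety of dimension $n\geq1$ over an arbitrary field. There is a constant $\kappa$ with the following property. If $m,D\geq2$ and $g_1,\dots,g_m$ are commuting slow automorphisms of $Z$ of degree at most $D$, then
\[
\deg(g_1\cdots g_m)\leq D^{\kappa(\log m)^{n+1}}.
\]
\end{maintheorem}

The trivial bound is $D^m$. We prove Main Theorem~\ref{main.C} in Sect.~\ref{sec.degrees} using Siu's inequality, a tool applied to degrees by Dang \cite{Da20} and, in recursive form, by Xie \cite{Xie}. In Sect.~\ref{sec.additive} we use the estimate to construct $\GG_a$-actions on $Y$. In characteristic zero this step combines distortion (compare \cite{CC20}) with a dimension count of Urech \cite{Ur18}. In Sect.~\ref{sec.field} we recover the function field from a matrix ring over the additive polynomials. The resulting field isomorphism is made canonical in Sect.~\ref{sec.canonical}, and this yields its equivariance.

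\section{Translation groups}\label{sec.translation}

In this section $X$ is an affine variety, $R=\OO(X)$ and $L=\kk(X)$. We identify $\Aut(X)$ with $\Aut_\kk(R)\subset\Aut_\kk(L)$. A \emph{$\GG_a$-subgroup} of $\Aut(X)$ is the image of $\GG_a(\kk)$ under a non-trivial $\GG_a$-action.

\subsection{Additive polynomials}\label{subsec.additive}
For a field $K$, let $\Lambda_K$ be the ring of additive polynomials in one variable under composition. It is $K$ in characteristic zero. Otherwise it is the twisted polynomial ring $K\{\tau\}$ with $\tau a=a^p\tau$. It is a domain with unit group $K^\times$, and $\Mat_r(\Lambda_K)$ is the endomorphism ring of $\GG_{a,K}^r$.

By division with remainder, submodules of free left $\Lambda_K$-modules of finite rank are free, and $\GL_r(\Lambda_K)$ is generated by diagonal and elementary matrices. A \emph{vector group} is an algebraic group isomorphic to some $\GG_a^r$. Quotients of vector groups are vector groups, and a vector subgroup of a vector group is a direct factor. In positive characteristic this follows from the freeness just mentioned and the anti-equivalence in \cite[IV, \S3, 6.7]{DG70}.

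\subsection{Lattices and shears}

\begin{definition}
Let $E\subset\Aut_\kk(L)$ be a subgroup, and put $K=L^E$ and $C=R\cap K$. We call $E$ a \emph{translation group of rank $r\geq1$} if $K$ is the quotient field of $C$ and there are $x_1,\dots,x_r$, algebraically independent over $K$, with
\[
K\cdot R=K[x_1,\dots,x_r]\qquad\text{and}\qquad E=\{t_a\mid a\in K^r\}.
\]
Here $t_a$ is the $K$-automorphism $x_i\mapsto x_i+a_i$. We call the $x_i$ \emph{coordinates} and put
\[
A(E)=E\cap\Aut(X).
\]
A \emph{lattice} is a subgroup $\{t_a\mid a\in(cC)^r\}$ with $0\neq c\in C$.
\end{definition}

We denote the standard basis of $K^r$ by $e_1,\dots,e_r$. For $1\leq s\leq r$, the translations of $x_1,\dots,x_s$ over $K(x_{s+1},\dots,x_r)$ form a translation group $F$ of rank $s$. We write $F\prec E$ if $F$ arises in this way from some coordinates of $E$. Note that $F$ is not a subgroup of $E$ unless $s=r$.

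\begin{lemma}\label{lem.centralizer}
Let $C_0\subset K$ be an infinite subring, let $0\neq c\in C_0$ and let $N=\{t_a\mid a\in(cC_0)^r\}$.
\begin{enumerate}[leftmargin=*]
\item If $f\in L$ and $tf-f\in K$ for all $t\in N$, then $f$ is an additive polynomial in the $x_i$ plus a constant. In particular $L^N=K$.
\item If a field automorphism $g$ of $L$ commutes with $N$, then $g(K)=K$, $g$ is the identity on $C_0$, and $gx_i-x_i\in K$ for all $i$.
\end{enumerate}
In particular, the centralizer of a lattice in the group of all field automorphisms of $L$ is $E$.
\end{lemma}

\begin{proof}
(1) The group $N$ is Zariski dense in $\GG_{a,K}^r$ and preserves the polar divisor of $f$. So $f$ is a polynomial. The identity $f(x+a)-f(x)=f(a)-f(0)$ holds for $t_a\in N$, hence identically in $a$.

(2) We have $g(K)=K$ because $K=L^N$. Since $t_agx_i=gx_i+g(a_i)$, part (1) shows that $gx_i$ is an additive polynomial $P_i$ plus a constant, with $P_i(a)=g(a_i)$ for $t_a\in N$. Thus $P_i=P(x_i)$, where $P\in\Lambda_K$ agrees with $g$ on $cC_0$. As $g$ is multiplicative, $P(T)=T^q$ for some $q$. As $g$ is surjective, $q=1$. Hence $g$ is the identity on $cC_0$, and so on $C_0$.
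\end{proof}

By part (1) and \S\ref{subsec.additive}, any two systems of coordinates are related by a sequence of the following operations: permuting the $x_i$, adding constants, multiplying by non-zero constants, and replacing $x_1$ by $x_1+P(x_2)$ with $P\in\Lambda_K$.

If $u\in K[x_1,\dots,x_r]$ does not involve $x_i$, the \emph{shear} $s_i(u)$ is the $K$-automorphism that adds $u$ to $x_i$ and fixes the other coordinates.

\begin{lemma}\label{lem.shears}
For each system of coordinates there is $0\neq c\in C$ such that, for all $u\in cR$ not involving $x_i$, the map $\lambda\mapsto s_i(\lambda u)$ is a $\GG_a$-action on $X$.
\end{lemma}

\begin{proof}
Choose $0\neq d\in C$ with $dx_j\in R$ for all $j$. Write finitely many generators of $R$ as polynomials in the $dx_j$ with coefficients in $c^{-1}C$. If $f$ is one of these generators, then $s_i(\lambda u)f-f$ lies in $uc^{-1}R[\lambda]\subset R[\lambda]$.
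\end{proof}

After scaling we can assume that all $x_j$ lie in $R$. If moreover $c$ is as in Lemma~\ref{lem.shears}, we say that $(x,c)$ is \emph{integral}. Let $I_c\subset\Lambda_K$ be the set of additive polynomials with coefficients in $cC$. For $P\in I_c$ and $i\neq j$, the shear $s_i(P(x_j))$ then lies in $\Aut(X)$ and normalizes $A(E)$, since
\begin{equation}\label{eq.conj}
s_i(P(x_j))\,t_a\,s_i(P(x_j))^{-1}=t_{a-P(a_j)e_i}.
\end{equation}

\begin{lemma}\label{lem.submodule}
Let $(x,c)$ be integral. A non-trivial subgroup $N\subset A(E)$ that is normalized by all $s_i(yx_j)$, with $y\in cC$ and $i\neq j$, contains a lattice if $r\geq2$.
\end{lemma}

\begin{proof}
Take $t_a\in N$ with $a_j\neq0$, and note that $a_j=t_ax_j-x_j\in C$. By \eqref{eq.conj}, $N$ contains the translations by $ca_jCe_i$ for $i\neq j$. Applying \eqref{eq.conj} again gives the translations by $c^2a_jCe_j$.
\end{proof}

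\subsection{Actions of vector groups}
The next lemma is essentially due to Rosenlicht. In characteristic zero, the groups $A(E(W))$ are the maximal commutative unipotent subgroups described in \cite{RvS}.

\begin{lemma}\label{lem.vector}
Let a vector group $W$ act non-trivially on $X$, and put $K=L^{W(\kk)}$. The centralizer $E(W)$ of $W(\kk)$ in $\Aut_K(L)$ is a translation group with fixed field $K$. Its rank is the dimension of the general orbits.

If $W_1\subset\dots\subset W_m\subset W$ are vector subgroups acting non-trivially, then there is one system of coordinates of $E(W)$ exhibiting all the relations $E(W_i)\prec E(W)$.
\end{lemma}

\begin{proof}
Every non-zero $W$-stable ideal of $R$ contains a non-zero invariant. Applied to ideals of denominators, this shows that $K$ is the quotient field of $R\cap K$. It also shows that $R_K=K\cdot R$ has no proper non-zero stable ideal.

The same holds for $R_K\otimes_K\overline K$. Indeed, in a non-zero stable ideal take an element $\sum f_i\otimes\lambda_i\neq0$ of minimal length. With the $\lambda_i$ fixed, the possible $f_1$ form a stable ideal of $R_K$, so we may assume $f_1=1$. By minimality all $f_i$ are then invariant, and the element is a unit.

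Hence $\Spec R_K$ is geometrically reduced and homogeneous under $W_K$. As $W$ is commutative, it is a torsor under a quotient of $W_K$. This quotient is some $\GG_{a,K}^r$, so the torsor is trivial. This gives coordinates and a translation group $E$ in which the image of $W(\kk)$ is Zariski dense. If $g\in\Aut_K(L)$ commutes with $W(\kk)$, then the $gx_i-x_i$ are invariant, so $g\in E$. Thus $E=E(W)$.

The images of the $(W_i)_K$ in $\GG_{a,K}^r$ form a chain of vector subgroups. By \S\ref{subsec.additive} we can choose coordinates in which each of them is spanned by an initial segment of $e_1,\dots,e_r$.
\end{proof}

We call the rank of $E(W)$ the \emph{rank of $W$}.

\section{Degrees of products of commuting automorphisms}\label{sec.degrees}

In this section we prove Main Theorem~\ref{main.C}. Let $V\subset\OO(Z)$ be the span of $1$ and the coordinate functions, and let $V^d$ be the span of the products of $d$ elements of $V$. The \emph{degree} $\deg(g)$ is the least $d\geq1$ with $gV\subset V^d$. It is submultiplicative and does not change under field extensions, so we may assume that the ground field is algebraically closed.

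We use numerical classes of $\RR$-Cartier divisors on normal projective birational models of $Z$, identified under pull-back. The group $\Aut(Z)$ acts on them and preserves intersection numbers. Write $B\leq B'$ if $B'-B$ is pseudo-effective. For a nef and big class $B$ put
\[
\delta_B(g)=n\,\frac{(gB\cdot B^{n-1})}{(B^n)}.
\]
Siu's inequality says that $B'\leq n\frac{(B'\cdot B^{n-1})}{(B^n)}B$ for every nef class $B'$. It holds in all characteristics, see \cite[Theorem~2.2.15]{La04} and \cite{Da20}. Therefore
\begin{equation}\label{eq.siu}
gB\leq\delta_B(g)B\qquad\text{and}\qquad\delta_B(gh)\leq\delta_B(g)\delta_B(h).
\end{equation}
Conversely, $gB\leq\lambda B$ implies $\delta_B(g)\leq n\lambda$. Let $H$ be the hyperplane class on the normalized projective closure of $Z$. The ratio $\delta_H/\deg$ lies between two positive constants \cite[\S2.1]{CRX23}.

The idea is to find a polarization for which all subproducts have bounded degree, and then to move from it to $H$ along a line.

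\begin{proof}[Proof of Main Theorem~\ref{main.C}]
Let $\mathcal P$ be the set of products $g_ig_{i+1}\cdots g_j$. For $e\in\ZZ^m$ write $g^e=\prod g_i^{e_i}$ and $|e|=\sum|e_i|$. Consider the nef and big class
\[
M=\sum_{|e|\leq\rho}2^{-|e|/m}g^eH\ \geq\ H.
\]
For $g\in\mathcal P$, the class $gM$ is at most $2M$ plus a sum of terms $2^{1-|e|/m}g^eH$ with $\rho<|e|\leq\rho+m$. The number of these terms is polynomial in $\rho$, and $\delta_H(g^e)$ is subexponential in $|e|$ because the $g_i$ are slow. By \eqref{eq.siu} their sum is at most $H$ when $\rho$ is large. We fix such a $\rho$, so that $gM\leq3M$ for all $g\in\mathcal P$.

For $t>0$ put $B_t=H+tM$ and $\delta_t=\delta_{B_t}$. Then
\[
\delta_t(g)=\frac{P_g(t)}{v(t)},\qquad v(t)=(B_t^n)=\sum_{j=0}^nv_jt^j,
\]
where the polynomials $P_g$ and $v$ have non-negative coefficients. Let $D_1$ be $n$ times the maximum of $3$ and the $\delta_H(g_i)$. Then $\delta_t(g_i)\leq D_1$ for all $i$ and $t$, and $D_1/D$ is bounded by a constant depending only on $Z\subset\AA^N$. Put
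\[
\mu(t)=\max\bigl(D_1,\ \max_{g\in\mathcal P}\delta_t(g)\bigr).
\]
For large $t$ we have $\mu(t)\leq2D_1$. For small $t$ we have $\delta_H(g_1\cdots g_m)\leq2\mu(t)$. The interval between two such values is a union of at most $n+1$ intervals $[a,b]$, on each of which one monomial $v_jt^j$ is the largest term of $v(t)$. It therefore suffices to prove that on such an interval
\begin{equation}\label{eq.range}
\mu(a)\leq Q^{2n\lceil\log_2m\rceil+1},\qquad\text{where } Q=2(n+1)\mu(b).
\end{equation}

Let $a\leq s\leq t\leq b$. We have $v_jt^j\leq v(t)\leq(n+1)v_jt^j$ on $[a,b]$. Estimating the terms of $P_g(t)/t^j$ with negative exponent at $s$, and the others at $b$, gives
\begin{equation}\label{eq.decay}
\delta_t(g)\leq(n+1)\Bigl(\frac st\,\delta_s(g)+\delta_b(g)\Bigr).
\end{equation}
Put $t_i=\min(b,aQ^{2i})$. We claim that $\delta_{t_i}(g)\leq Q$ for every $g\in\mathcal P$ with at most $2^i$ factors. This is clear for $i=0$. Suppose that it holds for $i$, and let $g$ have at most $2^{i+1}$ factors. Then $\delta_{t_i}(g)\leq Q^2$ by \eqref{eq.siu}. If $t_{i+1}=b$, there is nothing to prove. Otherwise \eqref{eq.decay} gives
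\[
\delta_{t_{i+1}}(g)\leq(n+1)(1+\mu(b))\leq Q.
\]
This proves the claim. Since $\delta_a(g)\leq(t_i/a)^n\delta_{t_i}(g)$, the case $i=\lceil\log_2m\rceil$ gives \eqref{eq.range}.
\end{proof}

\section{The automorphism group detects additive group actions}\label{sec.additive}

From now on $X$ and $Y$ are affine varieties and $\theta\colon\Aut(X)\to\Aut(Y)$ is a group isomorphism. We keep the notation of Sect.~\ref{sec.translation} and put $R'=\OO(Y)$ and $L'=\kk(Y)$.

\begin{definition}
A translation group $E$ on $X$ is \emph{admissible} if its rank is at least $2$ and $\theta(A(E))$ contains a $\GG_a$-subgroup of $\Aut(Y)$.
\end{definition}

This property is invariant under conjugation by $\Aut(X)$. By Lemma~\ref{lem.centralizer}, it suffices to find a $\GG_a$-subgroup that commutes with the image of some lattice in $A(E)$.

\subsection{Characteristic zero}

\begin{proposition}\label{prop.zero}
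Assume $p=0$ and let $E$ have rank at least $2$. If some non-trivial $t\in A(E)$ is conjugate to $t^4$ in $\Aut(X)$, then $E$ is admissible.
\end{proposition}

\begin{proof}
Choose $(x,c)$ integral with $t=t_{be_2}$, where $0\neq b\in C$. Fix a closed embedding of $Y$, with $V\subset R'$ as in Sect.~\ref{sec.degrees}, and put $n=\dim Y$. In a suitable finitely generated group, $t^{\pm N}$ has word length $O(\log N)$. So there is $\kappa_1>0$ with $\deg\theta(t^{\pm N})\leq N^{\kappa_1}$ for all $N\geq2$.

Fix $j\geq2$. For $f\in\QQ[z]$ of degree at most $j+1$ put
\[
\sigma(f)=s_1\bigl(cb^{j+1}f(x_2/b)\bigr)\in\Aut(X).
\]
The map $\sigma$ is a homomorphism, and $t^i\sigma(f)t^{-i}=\sigma(f(z+i))$. Write $\Delta_if=f(z+i)-f(z)$. If $\deg f\leq j$, then $f=\Delta_1h$ with $\deg h\leq j+1$. So $\sigma(f)$ is a commutator in the nilpotent group generated by $t$ and $\sigma(h)$. Its powers have sublinear word length there, hence $\theta(\sigma(f))$ is slow.

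Put $u=\sigma(1)\in A(E)$. Let $0\leq M<N^j$, with base $N$ expansion $M=\sum_{e=1}^jm_eN^{e-1}$. Then
\[
M=\sum_{e=1}^j\Delta_N^{e-1}\Delta_{m_e}(z^e/e!).
\]
Thus $u^M$ is a product of $j(j+1)$ commuting elements $t^i\sigma(f)t^{-i}$. Here $0\leq i\leq jN$, and $f$ belongs to a finite set of polynomials of degree at most $j$ that depends only on $j$. For large $N$, the images of these factors under $\theta$ have degree at most $N^{3\kappa_1}$. Main Theorem~\ref{main.C} gives
\[
\deg\theta(u)^M\leq N^{\kappa_2(\log j)^{n+1}},
\]
with $\kappa_2$ independent of $j$. Choose $j$ so large that the exponent is at most $j/(2n)$. Since $\dim V^d=O(d^n)$, the $N^j$ linear maps $\theta(u)^M|_V$ lie in a space of dimension $O(N^{j/2})$. For large $N$ they are linearly dependent. So a non-zero polynomial in $\theta(u)$ kills $V$, and $\theta(u)$ acts locally finitely on $R'$.

The elements $a\in A(E)$ with $\theta(a)$ locally finite form a subgroup $A_0$, which is stable under the normalizer of $A(E)$. It contains a lattice by Lemma~\ref{lem.submodule}.

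Suppose that all elements of $\theta(A_0)$ are semisimple. The neutral components of the Zariski closures of its finitely generated subgroups form a directed family of tori of dimension at most $n$. Let $S$ be the largest one. The divisible group $\{\theta(s_1(\lambda cx_2))\mid\lambda\in\QQ\}$ normalizes $S$. It centralizes $S$, because $\GL_m(\ZZ)$ has no non-trivial divisible subgroup. On the other hand, some power of each element of $\theta(A_0)$ lies in $S$. So $S$ contains $\theta(t_{ae_2})$ for some $a\neq0$, which contradicts \eqref{eq.conj}.

Hence some element of $\theta(A_0)$ has a non-trivial unipotent part. Its logarithm defines a $\GG_a$-action on $Y$ that commutes with $\theta(A(E))$.
\end{proof}

\subsection{Positive characteristic}
We need the following fact on unipotent groups. Let $K_0$ be a finitely generated field of characteristic $p$, and let $H$ be a smooth commutative unipotent $K_0$-group that contains no $\GG_a$. Then $H(K_0)$ is bounded for every divisorial valuation of $K_0$. Indeed, $H$ acquires no $\GG_a$ over separable extensions \cite[Proposition~B.3.2]{CGP15}, and the valuation ring is excellent, so \cite[\S10.2, Theorem~1]{BLR90} applies.

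\begin{proposition}\label{prop.positive}
Assume $p>0$ and let $E$ have rank $r\geq2$. If $C$ is not algebraic over $\FF_p$, then $E$ is admissible.
\end{proposition}

\begin{proof}
\emph{Step 1: A finitely generated subgroup.}
Choose $(x,c)$ integral. For a finite set $S\subset cC$, let $\mathfrak m_S$ be the $\FF_p$-span of the non-empty products of elements of $S$, and put $A_S=\{t_a\mid a\in\mathfrak m_S^{\oplus r}\}$. Let $\Gamma_S$ be the group generated by
\begin{equation}\label{eq.generators}
t_{ye_i},\quad s_i(yx_j),\quad s_i(yx_j^p)\qquad(y\in S,\ i\neq j).
\end{equation}
By \eqref{eq.conj}, $A_S$ is a normal subgroup of $\Gamma_S$. In the rest of the proof, these groups act on $L'$ through $\theta$.

Let $K_S$ be the algebraic closure in $L'$ of the fixed field of $A_S$. It decreases as $S$ grows. Fix $S$ such that $K_S$ has minimal transcendence degree and $S$ contains an element transcendental over $\FF_p$. Then $K_S=K_{S'}$ for all $S'\supset S$, so $K_S$ is stable under every $\Gamma_{S'}$.

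The infinite group $A_S$ acts on $K_S$ through a finite group. Hence the kernel of the action of $\{t_a\mid a\in(cC)^r\}$ on $K_S$ is non-trivial, and it contains a lattice by Lemma~\ref{lem.submodule}. It therefore suffices to prove:
\begin{itemize}
\item[($\ast$)] There is a non-trivial $\GG_a$-action on $Y$ that commutes with every automorphism of $Y$ which commutes with $A_S$ and fixes $K_S$ pointwise.
\end{itemize}

Choose a finitely generated $\Gamma_S$-stable subring $R_0\subset R'$ with $\kk\cdot R_0=R'$. For this, take generators of $R'$ together with the coefficients of the formulas for the elements \eqref{eq.generators} and their inverses. Let $L_0$ be the quotient field of $R_0$. The algebraic closure $\FF_q$ of $\FF_p$ in $L_0$ lies in $\kk$, and we may assume $\FF_q\subset R_0$. Then $Z=\Spec R_0$ is a variety over $\FF_q$. Let $n=\dim Z$, and let $V\subset R_0$ be as in Sect.~\ref{sec.degrees}. Let $D\geq2$ bound the degrees of the elements \eqref{eq.generators} and their inverses. Finally put $K_0=L_0^{A_S}$, a $\Gamma_S$-stable subfield of $K_S$.

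\emph{Step 2: Large subgroups of small degree.}
Let $A_\ell$ be generated by the conjugates of the $t_{ye_i}$ under words of length at most $\ell$ in $\Gamma_S$. The $A_\ell$ form an increasing sequence of finite elementary abelian $p$-groups with union $A_S$. Every element of $A_\ell$ is a product of $\exp(O(\ell))$ commuting elements of order $p$ and degree at most $D^{2\ell+1}$. By Main Theorem~\ref{main.C}, the maximal degree $d_\ell$ of an element of $A_\ell$ satisfies
\begin{equation}\label{eq.small}
\log d_\ell=O(\ell^{n+2}).
\end{equation}

If $t_{ae_j}\in A_\ell$ and $i\neq j$, then $t_{yae_i}$ and $t_{ya^pe_i}$ lie in $A_{\ell+1}$ for all $y\in S$. Every integer $e\geq1$ is reached from $1$ in at most $p(\log_pe+1)$ steps of the form $e\mapsto e+1$ or $e\mapsto pe+1$. Hence
\begin{equation}\label{eq.large}
t_{y^ee_i}\in A_\ell\qquad\text{for all $y\in S$, all $i$ and }1\leq e\leq p^{\ell/p-1}.
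\end{equation}

\emph{Step 3: For large $\ell$, every $A_\ell$-invariant element of the $K_0$-span $K_0V^{d_{\ell+1}}$ lies in $K_0$.}
For $0\leq i\leq n+1$, adjoin to $K_0$ the $A_{\ell-i}$-invariants in $K_0V^{D^id_{\ell+1}}$, and let $I_i$ be the algebraic closure of this field in $L_0$. Then $I_i\subset I_{i+1}$. Moreover, the elements \eqref{eq.generators} and their inverses map $I_i$ into $I_{i+1}$. Comparing transcendence degrees, we find $i\leq n$ with $I_i=I_{i+1}$. This field $I$ is $\Gamma_S$-stable.

Put $d=D^id_{\ell+1}$. Choose a transcendence basis of $I/K_0$ among the $A_{\ell-i}$-invariants in $K_0V^d$. Complete it by elements of $V$ to a transcendence basis $z_1,\dots,z_\nu$ of $L_0/K_0$. We claim that
\[
[L_0:K_0(z_1,\dots,z_\nu)]=O(d^\nu),
\]
with a constant independent of $\ell$. Indeed, suppose that $h$ elements of some $V^{m_0}$ are linearly independent over $K_0(z_1,\dots,z_\nu)$. Multiplying them by monomials in the $z_j$ gives
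\[
h\binom{m+\nu}{\nu}\leq\dim_{K_0}K_0V^{dm+m_0}=O\bigl((dm+m_0)^\nu\bigr),
\]
and the claim follows as $m\to\infty$.

The degree of $I$ over the field generated by $K_0$ and the chosen transcendence basis of $I/K_0$ satisfies the same bound. By \eqref{eq.small}, $A_{\ell-i}$ therefore acts on $I$ through a group of order $\exp(O(\ell^{n+2}))$. But the number of polynomials in $T\FF_p[T]$ of degree at most $p^{(\ell-n)/p-1}$ is doubly exponential in $\ell$. By \eqref{eq.large} and the pigeonhole principle, for large $\ell$ and each $y\in S$ there is $0\neq P_y\in T\FF_p[T]$ such that $t_{P_y(y)e_j}$ acts trivially on $I$ for all $j$.

Let $J$ be the ideal of $\FF_p[S]$ generated by the $P_y(y)$. It has finite index. The kernel of the action of $A_S$ on $I$ is normal in $\Gamma_S$, so by \eqref{eq.conj} it contains all $t_a$ with $a\in J^{\oplus r}$. Thus $A_S$ acts on $I$ through a finite group, and $I$ is algebraic over $K_0$.

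The algebraic closure of $K_0$ in $L_0$ is finite over $K_0$. For large $\ell$, the groups $A_\ell$ and $A_S$ induce the same automorphisms of it. Hence the $A_\ell$-invariants in $I$ lie in $K_0$, as required.

\emph{Step 4: The $K_0$-span $Q$ of $A_SV$ is finite dimensional.}
Fix $f\in V$ and let $Q_\ell$ be the $K_0$-span of $A_\ell f$. For large $\ell$, Step 3 shows that the socle of the $K_0[A_\ell]$-module $Q_{\ell+1}$ has dimension at most one. Since $A_\ell$ is a finite $p$-group, $K_0[A_\ell]$ is the injective hull of its only simple module. So $Q_{\ell+1}$ embeds into $K_0[A_\ell]$, and every endomorphism of $Q_{\ell+1}$ is multiplication by an element of this commutative algebra. This applies to the elements of $A_{\ell+1}$. Hence $Q_{\ell+1}=Q_\ell$ for all large $\ell$.

\emph{Step 5: Proof of $(\ast)$.}
Let $H$ be the Zariski closure of $A_S$ in $\GL(Q)$. It is a smooth commutative unipotent $K_0$-group that acts faithfully on the algebra $K_0\cdot R_0$.

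Suppose that $H$ contains no $\GG_a$. Consider the finitely many divisors at infinity of the normalized projective closure of $Z$. The restriction to $K_0$ of each of their valuations is trivial or divisorial. By the fact recalled above, the elements of $A_SV\subset R_0$ then have poles of bounded order along these divisors. So they lie in a finite dimensional $\FF_q$-vector space. This is impossible, since $A_S$ is infinite and acts faithfully on $R_0$.

Thus $H$ contains a $\GG_a$, which acts on $K_0\cdot R_0$ by a formula $f\mapsto\sum_j\partial_j(f)T^j$. On each finite dimensional $H$-stable subspace, $\partial_j$ is a $K_0$-linear combination of elements of $A_S$, because $A_S$ is dense in $H$.

By unipotence, every non-zero $A_S$-stable ideal of $R_0$ contains a non-zero invariant. So $K_0$ is the quotient field of $R_0\cap K_0$. After multiplying $T$ by a suitable element of this ring, we have $\partial_j(R_0)\subset R_0$ for all $j$. Linear combinations of elements of $A_S$ are $\kk$-linear on $L'$, so the $\partial_j$ extend to well-defined $\kk$-linear maps of $R'=\kk\cdot R_0$. These define a non-trivial $\GG_a$-action on $Y$. By the same description of the $\partial_j$, it commutes with every automorphism of $Y$ that commutes with $A_S$ and fixes $K_0$ pointwise.
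\end{proof}

\section{The automorphism group determines the function field}\label{sec.field}

Throughout this section, $E$ is an admissible translation group of rank $r$ on $X$, and $A=A(E)$.

\begin{lemma}\label{lem.partner}
There is a translation group $E'$ on $Y$ with $\theta(A)=A(E')$.
\end{lemma}

\begin{proof}
Any finitely many $\GG_a$-subgroups of $\theta(A)$ define an action of a vector group $W$ on $Y$. Choose $W$ of maximal rank and put $E'=E(W)$. If $U$ is a further $\GG_a$-subgroup of $\theta(A)$, then $E(W\times U)=E'$ by Lemma~\ref{lem.vector}. So $E'$ contains the group $N'$ generated by all these subgroups.

By Lemma~\ref{lem.submodule}, $\theta^{-1}(N')$ contains a lattice. Since $A(E')$ centralizes $N'$, Lemma~\ref{lem.centralizer} gives $A(E')\subset\theta(A)$. Since $\theta(A)$ is commutative, the same lemma applied to $Y$ gives equality.
\end{proof}

We say that a field isomorphism $\phi\colon L\to L'$ \emph{realizes $\theta$} on a subset of $\Aut(X)$ if $\theta(h)=\phi h\phi^{-1}$ for all $h$ in that subset. Let $\Phi(E)$ be the set of field isomorphisms that realize $\theta$ on $A$.

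\begin{theorem}\label{thm.field}
The set $\Phi(E)$ is non-empty, and $\Phi(E)=\phi E$ for each $\phi\in\Phi(E)$.
\end{theorem}

\begin{proof}
The second statement follows from Lemma~\ref{lem.centralizer}. For the first, let $E'$ be as in Lemma~\ref{lem.partner} and mark its data with a prime. Choose $(x,c)$ and $(x',c')$ integral. We regard $A$ and $A'=A(E')$ as subgroups of $K^r$ and $K'^{r'}$, and we put $\Lambda=\Lambda_K$ and $\Lambda'=\Lambda_{K'}$.

\emph{Step 1: The action of the normalizer.}
Let $h\in\Aut(Y)$ normalize $A'$. It induces a $\kk$-automorphism $\sigma$ of $K'$. By Lemma~\ref{lem.centralizer}(1), each $h^{-1}x_i'$ is an additive polynomial plus a constant. So $h$ acts on $A'$ by
\[
a\mapsto M(\sigma(a))\qquad\text{for some } M\in\Mat_{r'}(\Lambda').
\]

Maps of this form are independent: if a finite sum $\sum_\sigma M_\sigma\circ\sigma$ over distinct $\sigma$ vanishes on $A'$, then all $M_\sigma$ are zero. To see this, evaluate at $c'ye_j$ with $0\neq y\in C'$. Each coordinate of the result is a $K'$-linear combination of the multiplicative maps $y\mapsto\sigma(y)^q$, where $q$ is a power of $p$ (or $q=1$ if $p=0$). These maps are distinct, since their restrictions to the infinite field $\kk$ determine $q$. So Dedekind's lemma applies.

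\emph{Step 2: Shears act by matrices on $A'$.}
Fix $i\neq j$ and let $\mathcal H=\{s_i(P(x_j))\mid P\in I_c\}$. For $h\in\mathcal H$, let $M_h\circ\sigma_h$ be the action of $\theta(h)$ on $A'$. By \eqref{eq.conj}, $\mathcal H$ acts faithfully on $A$, and $(h-1)(g-1)=0$ on $A$ for all $g,h\in\mathcal H$. Hence
\[
M_{hg}\circ\sigma_h\sigma_g-M_h\circ\sigma_h-M_g\circ\sigma_g+1=0\qquad\text{on } A'.
\]

Suppose that $\sigma_h\neq\id$. As $\mathcal H$ is infinite, we can choose $g\neq1$ with $\sigma_h\sigma_g\neq\id$. By Step 1 the terms belonging to the identity of $K'$ must cancel. This forces $\sigma_g=\id$ and $M_g=1$, contradicting $g\neq1$.

So $\theta(h)$ acts by the matrix $M_h$. For $h\neq1$, the matrix $M_h-1$ is non-zero with square zero, whence $r'\geq2$. The situation is now symmetric in $X$ and $Y$.

\emph{Step 3: The matrix rings are isomorphic.}
Identify $A$ with $A'$ through $\theta$. Let $\mathcal R$ be the ring of those endomorphisms of this group that are given both by a matrix over $\Lambda$ and by a matrix over $\Lambda'$. It embeds in both matrix rings.

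By Step 2, $\mathcal R$ contains $Pe_{ij}$ for $P\in I_c$ and $i\neq j$, where the $e_{ij}$ are the matrix units. So it contains $P_1P_2e_{ij}$ for all $i,j$ and all $P_1,P_2\in I_c$. Let $\Sigma$ be the set of scalar matrices $y$ with $0\neq y\in c^2C$. Then $\Sigma\subset\mathcal R$, and for each $M\in\Mat_r(\Lambda)$ there is $y\in\Sigma$ with $yM\in\mathcal R$. Thus $\Mat_r(\Lambda)$ is the left ring of fractions $\Sigma^{-1}\mathcal R$. In the same way, $\Mat_{r'}(\Lambda')=\Sigma'^{-1}\mathcal R$.

For $z\in\mathcal R$, let $z'$ be the corresponding endomorphism of $\GG_{a,K'}^{r'}$. If $z'$ is not surjective, then $M'z'=0$ for some $M'\neq0$, and after clearing denominators we may take $M'$ in $\mathcal R$. So $z'$ is an isogeny whenever $z$ has zero left annihilator in $\Mat_r(\Lambda)$. This applies to every $y\in\Sigma$, and in characteristic zero it follows that $y'$ is invertible.

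If $p>0$, it also applies to $z=c^2\tau\in\mathcal R$. From $zy=y^pz$ and the multiplicativity of the degree of isogenies we get $\deg y'=(\deg y')^p$. So $y'$ has degree one and is again invertible.

By the universal property of rings of fractions, the embedding of $\mathcal R$ in $\Mat_{r'}(\Lambda')$ extends to a homomorphism
\[
\iota\colon\Mat_r(\Lambda)\to\Mat_{r'}(\Lambda').
\]
By symmetry, $\iota$ is an isomorphism.

\emph{Step 4: Choice of coordinates on $Y$.}
The idempotents $\iota(e_{ii})$ decompose $\GG_{a,K'}^{r'}$ into $r$ mutually isomorphic vector groups. Each has endomorphism ring isomorphic to the domain $\Lambda$, and is therefore $\GG_a$. So $r'=r$, and after a change of the coordinates $x'$ we have $\iota(e_{ij})=e_{ij}$. Then $\iota$ is given entrywise by a ring isomorphism $\Lambda\to\Lambda'$. It preserves units, so it restricts to a field isomorphism $\psi\colon K\to K'$.

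Let $a\in A$, and let $M\in\Mat_r(K)$ have first column $a/c$ and all other columns zero. Choose $y\in\Sigma$ with $yM\in\mathcal R$. Then $ya=yM(ce_1)$, so $\iota(y)\theta(a)=\iota(y)\iota(M)\theta(ce_1)$. Cancelling $\iota(y)$ gives $\theta(a)=\lambda\psi(a)$, with a non-zero $\lambda\in K'$ that does not depend on $a$. After scaling $x'$ we have $\lambda=1$. The extension of $\psi$ by $x_i\mapsto x_i'$ now lies in $\Phi(E)$.
\end{proof}

\begin{corollary}\label{cor.invariants}
Let $\phi\in\Phi(E)$.
\begin{enumerate}[leftmargin=*]
\item We have $\phi(\kk)=\kk$.
\item If $X$ and $Y$ are normal, then $\phi(R\cap K)=R'\cap\phi(K)$.
\item Every $F\prec E$ of rank at least $2$ is admissible.
\end{enumerate}
\end{corollary}

\begin{proof}
We use the notation of Step 4 above. The restriction of $\phi$ to $K$ is $\psi$. Choose $0\neq d'\in C'$ with $d'x_1'\in R'$. Then $d'a_1\in R'$ for all $a\in A'$. So for $f\in C$ we have $d'\psi(c)\psi(f)^m\in R'$ for all $m\geq0$. As $R'$ is noetherian, $\psi(f)$ is integral over $R'$. By symmetry this gives (2).

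It also shows that $\phi(\kk)$ is a subfield of the normalization of $R'$. Suppose that this subfield contains some $f\notin\kk$. Then $f$ is a dominant map from the normalization of $Y$ to $\AA^1$, so it misses only finitely many closed points. But $P(f)$ is a unit for every non-zero polynomial $P$ over the prime field, a contradiction. So $\phi(\kk)\subset\kk$, and symmetry gives (1).

For (3), note that $\phi$ maps each system of coordinates of $E$ to a system of coordinates of $E'$. Take one that exhibits $F\prec E$. Then $\theta(A(F))$ contains all elements of $A'$ that move only the first coordinate. These include a $\GG_a$-subgroup by Lemma~\ref{lem.shears}.
\end{proof}

\begin{corollary}\label{cor.birational}
Main Theorem~\ref{main.B} holds.
\end{corollary}

\begin{proof}
The given action defines a translation group of rank $2$ by Lemma~\ref{lem.vector}. Since $\dim X\geq3$, the ring $C$ is transcendental over $\kk$. Apply Proposition~\ref{prop.positive}, Theorem~\ref{thm.field} and Corollary~\ref{cor.invariants}(1).
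\end{proof}

\section{A canonical isomorphism of function fields}\label{sec.canonical}

The elements of $\Phi(E)$ differ by translations. In rank at least $3$ we now single out one of them. We will use repeatedly that if $\phi$ and $\phi t$ both realize $\theta$ on an element $h$, then $t$ commutes with $h$.

\begin{lemma}\label{lem.compatible}
Let $E$ be admissible and let $F\prec E$ have rank $s\geq2$. Then $\Phi(E)\cap\Phi(F)$ is non-empty, and hence a coset of $E\cap F$.
\end{lemma}

\begin{proof}
Choose coordinates exhibiting $F\prec E$, and put $K_F=K(x_{s+1},\dots,x_r)$. Let $\phi\in\Phi(E)$, $\chi\in\Phi(F)$ and $g=\phi^{-1}\chi$. Then $g$ commutes with $A(E)\cap A(F)$. We apply Lemma~\ref{lem.centralizer}(2) to $F$ with $C_0=C$. It shows that $g$ preserves $K_F$, is the identity on $K$, and satisfies $gx_i-x_i\in K_F$ for $i\leq s$.

Every $t\in A(E)$ normalizes $A(F)$, so $\theta(t)^{-1}\chi t\in\Phi(F)$. All elements of $\Phi(F)$ agree on $K_F$. Hence $g$ and $t$ commute on $K_F$. For $j>s$, the element $b_j=gx_j-x_j$ is therefore fixed by $A(E)$, so it lies in $K$. With $b=(0,\dots,0,b_{s+1},\dots,b_r)$ we get $t_b^{-1}g\in F$, and thus $\phi t_b\in\Phi(E)\cap\Phi(F)$.
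\end{proof}

\begin{proposition}\label{prop.canonical}
Let $E$ be admissible of rank $r\geq3$. There is a unique $\phi_E\in\Phi(E)$ that lies in $\Phi(F)$ for every $F\prec E$ of rank at least $2$. For $g\in\Aut(X)$ we have
\begin{equation}\label{eq.natural}
\phi_{gEg^{-1}}=\theta(g)\,\phi_E\,g^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Fix coordinates $x$, and let $F_j\prec E$ be the group of translations of the $x_i$, $i\neq j$, over $K(x_j)$. The set $\Phi(E)$ is a torsor under $E\simeq K^r$. By Lemma~\ref{lem.compatible}, membership in $\Phi(F_j)$ prescribes exactly the $j$-th coordinate in this torsor. So there is a unique $\phi_x\in\Phi(E)$ that lies in all $\Phi(F_j)$.

Let $F$ be the group of translations of $x_1,\dots,x_s$ over $K(x_{s+1},\dots,x_r)$, with $s\geq2$. For $j>s$ we have $F\prec F_j$, so the elements of $\Phi(F)$ and $\Phi(F_j)$ agree on $x_j$ by Lemma~\ref{lem.compatible}. An element of $\Phi(E)\cap\Phi(F)$ therefore differs from $\phi_x$ by an element of $E\cap F$. Hence $\phi_x\in\Phi(F)$.

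It remains to show that $\phi_x$ does not depend on $x$. Permuting, scaling and adding constants do not change the set of the $F_j$. So let $\tilde x$ arise by replacing $x_1$ with $\tilde x_1=x_1+P(x_2)$, where $P\in\Lambda_K$. The groups $F_j$ with $j\geq2$ are unchanged, so $\phi_{\tilde x}=\phi_xt_{be_1}$ for some $b\in K$. For suitable $0\neq y\in C$, the three shears in the identity
\[
s_3(y\tilde x_1)=s_3(yx_1)\,s_3(yP(x_2))
\]
lie in $A(\tilde F_1)$, $A(F_1)$ and $A(F_2)$, respectively. Thus both $\phi_{\tilde x}$ and $\phi_x$ realize $\theta$ on $s_3(y\tilde x_1)$. So $t_{be_1}$ commutes with this shear, and $b=0$.

Formula \eqref{eq.natural} follows from uniqueness.
\end{proof}

Call an action of a vector group $W$ on $X$ \emph{large} if $E(W)$ is admissible of rank at least $3$. In this case write $\phi_W=\phi_{E(W)}$. Next we compare two large actions that overlap in rank $2$.

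\begin{lemma}\label{lem.overlap}
Let $U\subset W_0\subset W$ and $\tilde U\subset\tilde W_0\subset\tilde W$ be chains of vector groups acting on $X$, with $W$ and $\tilde W$ large. Assume that $F=E(W_0)=E(\tilde W_0)$ has rank $2$ and that $E(U)=E(\tilde U)$ has rank $1$. Then $t=\phi_W^{-1}\phi_{\tilde W}$ lies in $F$ and fixes $L^U$ pointwise.
\end{lemma}

\begin{proof}
Both isomorphisms lie in $\Phi(F)$, so $t\in F$. Choose $(x,c)$ integral for $E(W)$ and adapted to the first chain. Then $K_F=L^F=K(x_3,\dots,x_r)$ and $L^U=K_F(x_2)$. Put $C_F=R\cap K_F$ and $q=\max(p,1)$.

We claim that $\phi_W$ realizes $\theta$ on $s_1(yx_2^q)$ for all $y\in c^2C_F$. Let $z\in cC_F$ and $\beta\in\kk$. The elements $s_2(z)$ and $s_1(\beta cz^{q+1})$ lie in $A(F)$. With $F_2$ as in the preceding proof, $s_1(\beta cx_2^{q+1})$ lies in $A(F_2)$. Conjugating this last element by $s_2(z)$ gives $s_1(\beta c(x_2+z)^{q+1})$. Hence $\phi_W$ realizes $\theta$ on $s_1(u(\beta,z))$, where
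\[
u(\beta,z)=\beta c\,(zx_2^q+z^qx_2).
\]
This proves the claim if $p=0$. If $p>0$, choose $\beta\notin\FF_p$ and use
\[
u(\beta^p,z)-u(1,\beta z)=(\beta^p-\beta)\,czx_2^p.
\]

Choose coordinates $\tilde x$ in the same way for the second chain. We have $K_F[x_1,x_2]=K_F[\tilde x_1,\tilde x_2]$ and $K_F[x_2]=K_F[\tilde x_2]$. So
\[
x_2=\alpha\tilde x_2+\gamma\qquad\text{and}\qquad\tilde x_1\in\alpha_1x_1+K_F[x_2],
\]
with $\alpha,\alpha_1\in K_F^\times$ and $\gamma\in K_F$. Writing $\tilde s_1$ for shears in the new coordinates, we get
\[
s_1(yx_2^q)=\tilde s_1(y\alpha_1\alpha^q\tilde x_2^q)\,\tilde s_1(y\alpha_1\gamma^q).
\]
For suitable $0\neq y\in C_F$, the claim applies to the left side for $W$ and to the first factor on the right for $\tilde W$, and the second factor lies in $A(F)$. So $\phi_W$ and $\phi_{\tilde W}$ both realize $\theta$ on $s_1(yx_2^q)$. Then $t$ commutes with this shear, which means that $tx_2=x_2$.
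\end{proof}

\begin{corollary}\label{cor.plane}
Let $W_0=U_1\times U_2\simeq\GG_a^2$ have rank $2$ and be contained in a large $W$.
\begin{enumerate}[leftmargin=*]
\item The isomorphism $\phi_{W_0}:=\phi_W$ does not depend on the choice of $W$. In particular, it realizes $\theta$ on every automorphism that normalizes the action of $W_0$ or of such a $W$.
\item Let $\Gamma\subset\Aut(X)$ be a group without proper subgroups of finite index that normalizes $E(U_1)$, $E(U_2)$ and $E(W_0)$. Then $\phi_{W_0}$ realizes $\theta$ on $\Gamma$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $F=E(W_0)$ and let $\Omega$ be an algebraic closure of $L^F$. The action defines a surjection $\pi\colon W_0(\Omega)\to\Omega^2$ with finite kernel, and $F\subset\Omega^2$. If $U\subset W_0$ is a line defined over $\kk$, an element of $F$ that fixes $L^U$ pointwise lies in $\pi(U(\Omega))$.

(1) Let $\tilde W\supset W_0$ be large, and write $\phi_W^{-1}\phi_{\tilde W}=\pi(w)$. By Lemma~\ref{lem.overlap}, each of the infinitely many lines $U$ meets the finite set $w+\ker\pi$. Two distinct lines therefore contain the same point of this set, and that point is $0$. Hence $\phi_W=\phi_{\tilde W}$. The last assertion follows from \eqref{eq.natural}.

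(2) For $g\in\Gamma$, apply Lemma~\ref{lem.overlap} to the chains $U_i\subset W_0\subset W$ and their conjugates under $g$. By \eqref{eq.natural}, $\theta(g)\phi_Wg^{-1}$ differs from $\phi_W$ by an element of the finite group $\pi(U_1(\Omega))\cap\pi(U_2(\Omega))$. So $\phi_W$ has a finite $\Gamma$-orbit, and is thus fixed by $\Gamma$.
\end{proof}

\section{The automorphism group determines the $G$-variety}\label{sec.G}

We now take up the assumptions of Main Theorem~\ref{main.A}. Fix a split maximal torus $T$ and a system of simple roots. Let $U_\alpha$ be the root group of $\alpha$, and let $U$ be generated by the positive root groups. Let $H_\alpha\subset\Aut(X)$ be generated by the images of $U_{\pm\alpha}(\kk)$. It is a non-trivial quotient of $\SL_2(\kk)$. Since $\kk$ is infinite, it is perfect and has no proper subgroup of finite index.

We use the following theorem of Grosshans \cite{Gr92}, in the generality proven by van der Kallen \cite{vdK14}.

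\begin{theorem}\label{thm.grosshans}
Let $G$ act rationally on a commutative $\kk$-algebra $B$, and let $B_0\subset B$ be a $G$-stable subalgebra containing $B^U$. Then $B$ is integral over $B_0$.
\end{theorem}

\begin{lemma}\label{lem.roots}
Let $W$ be a non-trivial product of pairwise commuting positive root groups, and let $\delta$ be a root.
\begin{enumerate}[leftmargin=*]
\item If $W$ has rank at least $2$, then $E(W)$ is admissible.
\item If $H_\delta$ normalizes $E(W)$, then $E(W)$ does not contain the image of $U_\delta(\kk)$.
\item If $H_\delta$ centralizes $W$, then $\rank(W\times U_\delta)>\rank W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $p=0$, each element of $U_\alpha(\kk)$ is conjugate to its fourth power under $\alpha^\vee(2)$, so Proposition~\ref{prop.zero} applies. If $p>0$, then $R^U\neq\kk$ by Theorem~\ref{thm.grosshans}, so Proposition~\ref{prop.positive} applies.

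(2) Otherwise $E(W)$ contains the conjugate image of $U_{-\delta}(\kk)$ as well, and $H_\delta$ is commutative.

(3) Otherwise $E(W\times U_\delta)=E(W)$, which contradicts (2).
\end{proof}

\begin{proposition}\label{prop.equivariant}
There are non-adjacent simple roots $\alpha,\delta$ and an element $\phi\in\Phi(E(U_\alpha U_\delta))$ that realizes $\theta$ on $G(\kk)$.
\end{proposition}

\begin{proof}
The Dynkin diagram is a forest with at least four nodes. So there are distinct simple roots $\alpha,\beta,\delta$ such that $\delta$ is adjacent to neither $\alpha$ nor $\beta$. We first show that, after possibly exchanging $\alpha$ and $\beta$, the isomorphism $\phi=\phi_{U_\alpha U_\delta}$ is defined and realizes $\theta$ on $H_\alpha$ and $H_\delta$.

\emph{Case 1: $\alpha$ and $\beta$ are not adjacent.}
By Lemma~\ref{lem.roots}, $W=U_\alpha U_\beta U_\delta$ is large, and any two of its factors form a subgroup of rank $2$. Each of $H_\alpha$ and $H_\delta$ centralizes such a subgroup. So Corollary~\ref{cor.plane}(1) applies.

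\emph{Case 2: $\alpha$ and $\beta$ are adjacent.}
They span an irreducible root system of rank $2$. We may assume that $\alpha$ is long in it. Let $\gamma$ be its highest root. For $\varepsilon\in\{\alpha,\beta\}$, let $W_\varepsilon$ be the product of the root groups belonging to roots in $\gamma+\ZZ\varepsilon$. In these roots the other simple root has its maximal coefficient. Hence $W_\varepsilon$ is a vector group normalized by $H_\varepsilon$. It contains $U_\gamma$ and is centralized by $H_\delta$.

If $W_\alpha$ and $W_\beta$ both had rank $1$, then $E(U_\gamma)$ would be normalized by $H_\alpha$ and $H_\beta$, hence by $H_\gamma$. This contradicts Lemma~\ref{lem.roots}(2). So $\rank W_\varepsilon\geq2$ for at least one $\varepsilon$. For each such $\varepsilon$, the group $W_\varepsilon U_\delta$ is large. Therefore $\phi=\phi_{U_\gamma U_\delta}$ is defined, and it realizes $\theta$ on $H_\varepsilon$.

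For such an $\varepsilon$, there is also a root group $U_\eta\subset W_\varepsilon$ such that $U_\gamma U_\eta$ has rank $2$. Then $\phi=\phi_{U_\gamma U_\eta}$, so $\phi$ realizes $\theta$ on $H_\delta$.

If instead $W_\varepsilon$ has rank $1$, then $H_\varepsilon$ normalizes the three groups
\[
E(U_\gamma)=E(W_\varepsilon),\qquad E(U_\delta),\qquad E(U_\gamma U_\delta)=E(W_\varepsilon U_\delta).
\]
So $\phi$ realizes $\theta$ on $H_\varepsilon$ by Corollary~\ref{cor.plane}(2). Finally, some element of $\langle H_\alpha,H_\beta\rangle$ conjugates $U_\gamma U_\delta$ to $U_\alpha U_\delta$. Thus $\phi=\phi_{U_\alpha U_\delta}$ by \eqref{eq.natural}.

In both cases, conjugation by an element of $H_\alpha H_\delta$ shows that also $\phi=\phi_{U_{-\alpha}U_{-\delta}}$. Let $\eta\neq\alpha,\delta$ be a simple root. Then $U_{-\eta}$ centralizes $U_\alpha U_\delta$, and $U_\eta$ centralizes $U_{-\alpha}U_{-\delta}$. Moreover, $T(\kk)$ normalizes $U_\alpha U_\delta$. By Corollary~\ref{cor.plane}(1), $\phi$ realizes $\theta$ on $T(\kk)$ and on $U_{\pm\eta}(\kk)$ for all simple roots $\eta$. These groups generate $G(\kk)$.
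\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main.A}]
Identify $L'$ with $L$ through the isomorphism $\phi$ of Proposition~\ref{prop.equivariant}. By Corollary~\ref{cor.invariants}(1), $R'$ becomes a finitely generated normal $\kk$-subalgebra of $L$. It is stable under $G(\kk)$. By Corollary~\ref{cor.invariants}(2), $R$ and $R'$ have the same $U_\alpha U_\delta$-invariants. In particular
\begin{equation}\label{eq.U}
R\cap L^U=R'\cap L^U.
\end{equation}
We have to show that $R=R'$. Recall that $G(\kk)$ is Zariski dense in $G$, so a $G(\kk)$-stable subspace of a rational $G$-module is a submodule.

The algebra $R\cap R'$ is $G$-stable and contains $R^U$. By Theorem~\ref{thm.grosshans}, $R$ is integral over it. As $R'$ is normal, $R\subset R'$.

Let $D$ be the union of the prime divisors of $X$ along which some element of $R'$ has a pole. There are finitely many of them, since $R'$ is finitely generated. The closed set $D$ is stable under $G(\kk)$, hence under $G$. As $X$ is normal, $R'$ is contained in the rational $G$-module $\OO(X\setminus D)$. So $G$ acts rationally on $R'$. By \eqref{eq.U} and Theorem~\ref{thm.grosshans}, $R'$ is integral over $R$, and therefore $R'=R$.
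\end{proof}

\section{Two examples}\label{sec.examples}

We close by showing that two features of Main Theorem~\ref{main.A} are necessary. The first example is a characteristic-free variant of the one in \cite{RvS21}.

\begin{example}[Normality]
Let $R\subset\kk[x_1,\dots,x_5]$ be the subring spanned by the monomials of even degree. The variety $X=\Spec R$ is normal and carries a faithful action of $\SL_5$. Its only singular point is the vertex, with maximal ideal $\mathfrak m$. So every automorphism of $R$ preserves $R'=\kk+\mathfrak m^2$. Conversely, every automorphism of $R'$ extends to its normalization $R$. Hence $\Aut(X)=\Aut(\Spec R')$, although $\Spec R'$ is not normal.
\end{example}

\begin{example}[The field automorphism]
Let $\sigma$ be a non-trivial automorphism of $\kk$. Let $Z$ be the complement of the origin in an elliptic curve whose $j$-invariant is moved by $\sigma$. The variety $X=Z\times\AA^5$ and its conjugate $X^\sigma=Z^\sigma\times\AA^5$ have isomorphic automorphism groups. Every morphism from an affine space to $Z$ or $Z^\sigma$ is constant. So a $\kk$-isomorphism $X\simeq X^\sigma$ would induce a $\kk$-isomorphism $Z\simeq Z^\sigma$, which does not exist.
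\end{example}

\end{document}
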